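\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title[Stability of the Yang--Mills Coulomb field]{Nonlinear stability of the Yang--Mills Coulomb field below the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Coulomb solution of the Yang--Mills equations with a static point charge $q$ is asymptotically stable when $\|\operatorname{ad}q\|<3/2$, for any compact gauge group and without symmetry assumptions. The stability estimate fails when $\|\operatorname{ad}q\|\geq3/2$. The proof combines a Hamiltonian reduction on the Einstein cylinder with a Hardy inequality obtained by partial wave decomposition.
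\end{abstract}
\maketitle

\section{Introduction and background}

The Yang--Mills equations on $\R^{1+3}$ with a point charge at rest at the origin are
\begin{equation}\label{YM}
\begin{cases}
\partial_ta=E+DA_0,\\
\partial_tE+[A_0,E]+d_a^*F_a=0,\\
\dv E+[a\cdot E]=4\pi q\,\delta_0 .
\end{cases}
\end{equation}
The potential $A=A_0\,dt+a$ takes values in the Lie algebra $\g$ of a compact matrix group $G$, the charge $q\in\g$ is given, and
\[
D=d+[a,\cdot\,],\quad F_a=da+\tfrac12[a\wedge a],\quad (d_a^*F_a)_i=-\sum_jD_j(F_a)_{ji},\quad [a\cdot E]=\sum_i[a_i,E_i].
\]
The curvature is $F=dt\wedge E+F_a$. With $r=|x|$, system \eqref{YM} has the static \emph{Coulomb solution}
\[
A^q=\frac qr\,dt,\qquad E^q=q\,\frac{x}{r^3},\qquad F^q=dt\wedge E^q.
\]
We fix an invariant scalar product on $\g$ and measure the strength of the source by the operator norm
\[
\alpha=\|\Lambda\|,\qquad \Lambda=\operatorname{ad}q=[q,\cdot\,].
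\]
For $G=SU(2)$, in physical units, $\alpha$ is the coupling constant times the charge, divided by $4\pi$.

System \eqref{YM} is the classical model for the field of an infinitely heavy quark. In electrodynamics the stability of the Coulomb field follows from superposition. In the non-abelian theory the perturbations are themselves charged, and Mandula \cite{Ma1,Ma2} discovered, by separating variables in the linearized equations, that unstable modes appear when $\alpha$ exceeds $3/2$. Small oscillations and screening were then studied by Magg \cite{Mg}, Sikivie and Weiss \cite{SW}, and Jackiw and Rossi \cite{JR}, among others. The subject has recently returned in the theory of Wilson lines as conformal defects \cite{AC}. On the rigorous side, Taubes \cite{Ta} considered the static energy of a uniformly charged ball. He proved that the Coulomb field minimizes it at small coupling and does not minimize it beyond Mandula's value. These works leave open whether the Coulomb field is stable for the \emph{nonlinear evolution} when $\alpha<3/2$.

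Much is known when $q=0$. Global existence is due to Eardley and Moncrief \cite{EM}, and to Klainerman and Machedon \cite{KM} in the energy space. Decay was obtained by Choquet-Bruhat and Christodoulou \cite{CC} for small data, by conformal compactification, and large data are treated in \cite{WYY}. Both decay results concern fields of zero total charge. For the abelian Maxwell--Klein--Gordon system a Coulomb tail at infinity is allowed in \cite{LS,YY}. None of this applies to a point source. The background has infinite energy near the origin, and it is scale invariant, so it is not a small perturbation at any scale. To our knowledge, even local existence for general perturbations of $A^q$ had not been proved for any $\alpha>0$.

In this paper we prove nonlinear stability in the whole range $\alpha<3/2$, and we show that the range is sharp. We compactify space to $S^3$, where the charge at infinity becomes a second point source whose value is one of the unknowns. Three difficulties then have to be handled. The first is that the constraints involve singular potentials; we solve them in the Coulomb gauge and obtain a renormalized Hamiltonian which is smooth on the energy space. The second is to recover the full equations from the reduced ones without creating a current on the sources. The third is the positivity of the Hessian up to $3/2$, which depends on Gauss' law and is proved on each partial wave. Once these points are settled, the nonlinear estimates close by differentiating in time only.

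We fix some notation before giving the statement.

\medskip\noindent\textbf{Notations.}
We write $\la x\ra=(1+|x|^2)^{1/2}$, and identify vector fields with $1$-forms. The symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$, applied to fields, denote the $L^2$ norm and the $L^2$ or duality pairing. Implicit constants may depend on $G$ and $q$.

A \emph{solution} of \eqref{YM} is a potential with $A-A^q\in H^1_{\rm loc}$ in space-time, including across $r=0$, which satisfies \eqref{YM} in the sense of distributions. The products are taken pointwise, and are locally integrable by Hardy's inequality. The initial value of $a$ is a trace, and that of $E$ is understood weakly through the second equation. We consider initial data $(a,E)$ with
\[
E=E^q+p\,\frac{x}{\la x\ra^3}+e,\qquad p\in\g,
\]
and we measure their distance from the Coulomb data by
\begin{equation}\label{eps}
\varepsilon=|p|+\sum_{j\leq2}\big\|\la x\ra^3r^{j-2}\nabla^ja\big\|+\sum_{j\leq1}\big\|\la x\ra^3r^{j-1}\nabla^je\big\|.
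\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be compact and $q\in\g$.

\emph{(i)} If $\alpha<3/2$, there exist $\varepsilon_0,C>0$ with the following property. For all data satisfying the third equation of \eqref{YM} and $\varepsilon\leq\varepsilon_0$, there is a global solution of \eqref{YM} such that
\begin{equation}\label{stab}
\|A-A^q\|_{H^1(Q)}\leq C_Q\,\varepsilon
\end{equation}
for every bounded open set $Q\subset\R^{1+3}$, and
\begin{equation}\label{decay}
\operatorname*{ess\,sup}_{t\in\R}\int_{\R^3}\big(1+(|t|-r)_+\big)^2\,|F-F^q|^2\,dx\leq C\varepsilon^2 .
\end{equation}

\emph{(ii)} If $\alpha\geq3/2$, there is a divergence free field $e\in C_c^\infty(\R^3\setminus\{0\})$ with the following property. No sequence of solutions $A_n$ on $Q=(0,4)\times\{r<4\}$, with data $(0,E^q+\varepsilon_ne)$ and $0<\varepsilon_n\to0$, satisfies $\|A_n-A^q\|_{H^1(Q)}=O(\varepsilon_n)$.
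\end{theorem}

\begin{remark}
By \eqref{decay}, the energy of $F-F^q$ in the region $r\leq|t|/2$, which contains the source, is $O(\varepsilon^2t^{-2})$. Thus the perturbation is radiated away and the charge is not screened. We do not claim that this rate is optimal for fixed $q$.
\end{remark}

\begin{remark}
The charge at infinity is $q+p$. It need not equal $q$, or commute with it. The solution in (i) is the restriction of a solution on the Einstein cylinder. It is unique up to gauge among the small solutions on the cylinder, see Theorem \ref{cyl}; this is the only uniqueness that we prove.
\end{remark}

\begin{remark}
The requirement $A-A^q\in H^1_{\rm loc}$ plays the role of a boundary condition at the source. Part (ii) says that for $\alpha\geq3/2$ estimate \eqref{stab} already fails on a finite time interval, whatever the gauge. It does not describe the screened state which is expected to form.
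\end{remark}

Section \ref{setup} contains the formulation on the cylinder and its Hamiltonian reduction. Theorem \ref{main} is proved in Section \ref{proof}. An abstract existence result and the facts we need about Whittaker functions are collected in the Appendix.

\section{The setup}\label{setup}

In this section $q$ is arbitrary. We describe fields on $S^3$ with two point sources and we eliminate the constraints.

\subsection{Two charges on the sphere}
The metric of $S^3$ is $d\chi^2+s^2d\omega^2$, with $s=\sin\chi$, and the poles are $N=\{\chi=0\}$ and $S=\{\chi=\pi\}$. We shall use the Sobolev embeddings, the Hardy inequality $\|f/s\|\lesssim\|f\|_{H^1}$, and its second order version
\begin{equation}\label{HR}
\|\chi^{-2}(\theta-\theta(N))\|+\|(\pi-\chi)^{-2}(\theta-\theta(S))\|\lesssim\|\theta\|_{H^2}.
\end{equation}
The space $C_c^\infty(S^3\setminus\{N,S\})$ is dense in $H^1$. Hence an identity between elements of $H^{-1}$ holds as soon as it holds off the poles. The closure of the same space in $H^2$ is $\{\theta:\theta(N)=\theta(S)=0\}$. Finally, a divergence free form in $H^1\subset L^6$ is orthogonal to $df$ for every $f\in W^{1,6/5}$. This includes functions with a Coulomb singularity.

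Set
\[
h=\frac{1-\chi\cot\chi}{\pi},\qquad m=s^2h'=\frac{\chi-\sin\chi\cos\chi}{\pi},\qquad \varphi_p=q\cot\chi-p\,h\quad(p\in\g).
\]
The function $h$ is smooth off $S$, and $h+\cot\chi$ is smooth off $N$. From $\Delta h=2/\pi-4\pi\delta_S$ and $-\Delta\cot\chi=4\pi(\delta_N-\delta_S)$ we get
\[
-\Delta\varphi_p=4\pi q\,\delta_N-4\pi(q+p)\,\delta_S+\frac{2p}\pi .
\]
A direct computation also gives
\begin{equation}\label{phi}
d\varphi_p=-(q+mp)\frac{d\chi}{s^2},\qquad [\varphi_p,d\varphi_p]=-\frac1\pi[q,p]\,d\chi .
\end{equation}
The second identity removes the only product which could be too singular.

\begin{definition}
A \emph{configuration} is a triple $(A_0,a,E)$ on $S^3$ of the form
\[
A_0=\varphi_p+b,\qquad E=e-d\varphi_p,\qquad (a,b,e,p)\in H^1\times H^1\times L^2\times\g .
\]
Its \emph{size} is the norm of $(a,b,e,p)$. A \emph{solution on the cylinder} is a family of configurations depending on a time $T$, with $(a,e,p)$ Lipschitz and $b$ bounded and measurable, such that for almost every $T$
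\begin{align}
\dot a&=E+DA_0,\label{c1}\\
\dot E+[A_0,E]+d_a^*F_a&=0,\label{c2}\\
\dv e+[a\cdot E]&=-2p/\pi.\label{c3}
\end{align}
\end{definition}

By Hardy's inequality and \eqref{phi}, the form $E+DA_0=e+db+[a,A_0]$ is in $L^2$, and all the terms of \eqref{c2} and \eqref{c3} are in $H^{-1}$. Equation \eqref{c3} is Gauss' law
\begin{equation}\label{gauss}
\dv E+[a\cdot E]=4\pi q\,\delta_N-4\pi(q+p)\,\delta_S .
\end{equation}

\begin{lemma}\label{gauge}
Let $\mathcal G=\{g\in H^2(S^3,G):g(N)=1\}$.
\begin{enumerate}
\item If $g\in\mathcal G$ and $(A_0,a,E)$ is a configuration, so is
\[
(g^{-1}A_0g,\ g^{-1}ag+g^{-1}dg,\ g^{-1}Eg).
\]
Its components are Lipschitz functions of $(g,a,b,e,p)$ on bounded sets. A Lipschitz curve in $\mathcal G$ maps solutions to solutions, if $g^{-1}\dot g$ is added to $A_0$.
\item Every small $a\in H^1$ is made divergence free by some $g\in\mathcal G$ which depends smoothly on $a$ and equals $1$ for $a=0$.
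\item If $a\in H^1$ is small and divergence free, then for every $1$-form $w\in H^1$ there is $\theta\in H^2$ with $\dv(w-D\theta)=0$ and $\|\theta\|_{H^2}\lesssim\|w\|_{H^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), define the new parameter $\tilde p$ by $q+\tilde p=g(S)^{-1}(q+p)g(S)$. Up to smooth terms, $\varphi_p$ equals $q\cot\chi$ near $N$ and $(q+p)\cot\chi$ near $S$. Apply \eqref{HR} to $g^{-1}qg$ and $g^{-1}(q+p)g$, and Hardy's inequality to their gradients. This gives
\[
g^{-1}\varphi_pg-\varphi_{\tilde p}\in H^1,\qquad g^{-1}(d\varphi_p)g-d\varphi_{\tilde p}\in L^2,
\]
with Lipschitz dependence. The other terms are controlled because $H^2$ is an algebra which multiplies $H^1$ and $L^2$. The equations are gauge covariant off the poles, and this suffices in $H^{-1}$.

Part (2) is the usual construction of the Coulomb gauge, cf.\ \cite{Uh}. Apply the implicit function theorem to $\dv(e^{-\theta}ae^{\theta}+e^{-\theta}de^{\theta})=0$. The derivative in $\theta$ at the origin is $\Delta$, an isomorphism between the functions of mean zero in $H^2$ and in $L^2$. Then take $g=e^\theta e^{-\theta(N)}$. Part (3) holds because $\dv D$ is a small perturbation of this isomorphism.
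\end{proof}

\subsection{The reduced Hamiltonian}
Our phase space is
\[
X=\{u=(a,\eta)\in H^1\times L^2:\ \dv a=\dv\eta=0\}.
\]
Since $S^3$ has no harmonic $1$-forms, $\|a\|_{H^1}\simeq\|da\|$ on $X$. We identify $X$ with its dual, and we define a bounded skew operator $J$ by
\[
\big(J(a,\eta),(a',\eta')\big)_X=\la a,\eta'\ra-\la\eta,a'\ra .
\]
For a configuration with $\dv a=0$ we write
\[
e=\eta-d\vartheta,\qquad b=\beta+\xi,
\]
where $\dv\eta=0$, the functions $\vartheta,\beta\in H^1$ have mean zero, and $\xi\in\g$. The constraints in this gauge are \eqref{c3} and
\begin{equation}\label{c4}
\dv(E+DA_0)=0 .
\end{equation}
Neither of them involves $\xi$.

\begin{proposition}\label{ham}
For small $u\in X$, equations \eqref{c3} and \eqref{c4} have a unique solution $(p,\vartheta,\beta)$. It is smooth in $u$ and vanishes at $u=0$. Moreover, there are smooth maps $H$ and $\kappa$ from a neighbourhood of $0\in X$ to $\R$ and $\g$, with $\kappa(0)=0$, such that
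\begin{equation}\label{dH}
H'(u)(a',\eta')=\la\eta+[a,\tilde A_0],\eta'\ra+\la d_a^*F_a+[\tilde A_0,E],a'\ra,\qquad \tilde A_0=\varphi_p+\beta+\kappa .
\end{equation}
One has $H'(0)=0$ and
\begin{equation}\label{hess}
H''(0)(u,u)=\|da\|^2+\|e_1\|^2-2\la\cot\chi\,\Lambda a,e_1\ra,
\end{equation}
where $e_1\in L^2$ has divergence free part $\eta$ and satisfies $\dv e_1=\Lambda a_\chi/s^2$.
\end{proposition}

\begin{proof}
The volume of $S^3$ is $2\pi^2$, and $a$ is orthogonal to gradients. So the integral of \eqref{c3} reads
\begin{equation}\label{p}
p=-\frac1{4\pi}\int_{S^3}[a\cdot\eta].
\end{equation}
Regarding $p$ as an independent variable for the moment, set
\[
K(u,p,\vartheta,\beta)=\tfrac12\|d\vartheta\|^2-\la d\beta,d\vartheta\ra+\big\la a,[\varphi_p+\beta,\ \eta-d\vartheta-d\varphi_p]\big\ra .
\]
By \eqref{phi} and the Hardy and Sobolev inequalities, $K$ is a continuous polynomial. Invariance of the scalar product of $\g$ gives
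\[
\partial_\beta K\cdot\beta'=-\la\dv e+[a\cdot E],\beta'\ra,\qquad \partial_\vartheta K\cdot\vartheta'=-\la E+DA_0,d\vartheta'\ra .
\]
Hence the constraints are equivalent to \eqref{p} together with $\partial_\beta K=\partial_\vartheta K=0$. The last two equations form an affine system for $(\vartheta,\beta)$. At $u=0$ it comes from the nondegenerate form $\frac12\|d\vartheta\|^2-\la d\beta,d\vartheta\ra$. It is therefore uniquely and smoothly solvable for small $u$.

Inserting this solution, define
\[
H(u)=\tfrac12\|\eta\|^2+\tfrac12\|F_a\|^2+K,\qquad \kappa(u)=\frac1{4\pi}\partial_pK .
\]
Since $K$ vanishes identically for $a=0$, we have $\kappa(0)=0$. The variations of $\vartheta$ and $\beta$ do not contribute to $H'$. The explicit dependence on $u$ gives \eqref{dH} without $\kappa$. By \eqref{p}, the variation of $p$ contributes
\[
\la[a,\kappa],\eta'\ra+\la[\kappa,\eta],a'\ra .
\]
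In the last term $\eta$ can be replaced by $E$, because $\dv a'=0$. This proves \eqref{dH}.

For the Hessian, note that $p=O(\|u\|_X^2)$ appears in $K$ only in terms containing $a$, so it can be set to zero. The linear part $e_1=\eta-d\vartheta_1$ of $e$ satisfies the linearization of \eqref{c3}, namely $\dv e_1=\Lambda a_\chi/s^2$. This equation cancels the quadratic terms of $K$ which contain $\beta$. The remaining ones are $\frac12\|d\vartheta_1\|^2+\la a,\cot\chi\,\Lambda e_1\ra$. Since $\Lambda$ is skew, \eqref{hess} follows.
\end{proof}

It remains to choose the constant $\xi$. The right choice keeps the charge at $N$ equal to $q$. Recall that $\g=\ker\Lambda\oplus\ran\Lambda$, and that $\Lambda$ is invertible on its range.

\begin{proposition}\label{equiv}
There is a smooth map $u\mapsto\xi(u)\in\ran\Lambda$ near $0\in X$, with $\xi(0)=0$, for which the following holds. Let $R(u)=([a,\xi-\kappa],[\eta,\xi-\kappa])$. The small Lipschitz solutions of
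\begin{equation}\label{red}
J\big(\dot u-R(u)\big)=H'(u)
\end{equation}
correspond, through the maps $p,\vartheta,\beta,\xi$, exactly to the solutions on the cylinder of small size for which $\dv a=0$ and the mean of $b$ lies in $\ran\Lambda$.
\end{proposition}

\begin{proof}
Let $u$ be a small Lipschitz curve, with $p,\vartheta,\beta$ given by Proposition \ref{ham}, and let $\xi$ first be any bounded measurable function of $T$. Denote by $M\in H^{-1}$ the left hand side of \eqref{c2}. By \eqref{c4} and \eqref{dH}, equation \eqref{red} with this $\xi$ says that \eqref{c1} holds and that $M$ annihilates the divergence free forms in $H^1$. Assume this. By Lemma \ref{gauge}(3), $M=0$ if and only if the continuous functional
\[
\ell(\theta)=\la M,D\theta\ra,\qquad\theta\in H^2,
\]
vanishes.

The magnetic term does not contribute to $\ell$, since $\la F_a,[F_a,\theta]\ra=0$. By \eqref{gauss},
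\[
\la E,D\theta\ra=-4\pi\la q,\theta(N)\ra_\g+4\pi\la q+p,\theta(S)\ra_\g .
\]
If $\theta(S)=0$, differentiation in $T$ gives $\la\dot E,D\theta\ra=-\la E,[\dot a,\theta]\ra$. Therefore
\begin{equation}\label{ell}
\ell(\theta)=\la[A_0,E],D\theta\ra-\la E,[\dot a,\theta]\ra=-\int_{S^3}\big\la E,D[A_0,\theta]\big\ra_\g .
\end{equation}
The second equality is a pointwise identity between the integrands. It follows from \eqref{c1} and $\la E_i,[E_i,\theta]\ra_\g=0$.

Fix a cutoff $\zeta(\chi)$ equal to $1$ near $N$ and to $0$ near $S$. We evaluate $\ell$ on four classes of functions, which together span a dense subspace of $H^2$.

(a) If $\theta$ is constant, then $D\theta=[a,\theta]$ is divergence free, and $\ell(\theta)=0$.

(b) If $\theta\in C_c^\infty(S^3\setminus\{N,S\})$, then $[A_0,\theta]\in H^1$ vanishes near the poles. So $\ell(\theta)=0$ by \eqref{ell} and \eqref{gauss}.

(c) Let $\theta=\zeta\sigma$ with $\sigma\in\ker\Lambda$. Then $f=[A_0,\theta]=\zeta[b-ph,\sigma]$ is in $H^1$, vanishes near $S$, and is pointwise orthogonal to $q$. The term $q\,d\cot\chi$ of $E$ is thus orthogonal to $df$, and
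\[
\ell(\theta)=-\la e+p\,dh,df\ra+\la[a\cdot E],f\ra=\la\dv e+2p/\pi+[a\cdot E],f\ra=0 .
\]

(d) Let $\theta=\zeta\sigma$ with $\sigma\in\ran\Lambda$. The form $\zeta\,d\cot\chi$ is the gradient of a function in $W^{1,6/5}$, so it is orthogonal to $\dot a$. The first expression in \eqref{ell} becomes
\[
\ell(\zeta\sigma)=\la[A_0,E],D(\zeta\sigma)\ra-\la e+p\,dh,[E+DA_0,\zeta\sigma]\ra=:\la\Xi(u,\xi),\sigma\ra_\g ,
\]
with $\Xi(u,\xi)\in\ran\Lambda$. No time derivative is left. The map $\Xi$ is smooth in $u\in X$ and affine in $\xi$. At $u=0$ we have $[A_0,E]=[\xi,q]\,d\chi/s^2$, whence $\Xi(0,\xi)=4\pi\Lambda\xi$. For small $u$, the equation $\Xi(u,\xi)=0$ thus has a unique solution $\xi(u)\in\ran\Lambda$, which is smooth and vanishes at $0$.

We conclude that, for $\xi\in\ran\Lambda$, we have $M=0$ if and only if $\xi=\xi(u)$. This proves both directions, since a solution with $\dv a=0$ satisfies \eqref{c4} by \eqref{c1}.
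\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first prove part (i), using an inequality which is established in Section \ref{ineq}. Part (ii) is independent and comes last.

\subsection{The strategy}
Let $\alpha<3/2$. We apply Proposition \ref{hardy} below to each component of the pair $(\Lambda a,e_1)$ in \eqref{hess}, and find
\[
H''(0)(u,u)\geq\|da\|^2-\tfrac49\|\Lambda\,da\|^2\geq\big(1-\tfrac49\alpha^2\big)\|da\|^2 .
\]
Hardy's inequality also gives $H''(0)(u,u)\geq\frac12\|e_1\|^2-C\|da\|^2$, and $\|e_1\|\geq\|\eta\|$. A convex combination of the two bounds yields
\begin{equation}\label{coer}
H''(0)(u,u)\gtrsim\|u\|_X^2 .
\end{equation}
Moreover $R(0)=0$ and $R'(0)=0$. So Proposition \ref{abs} of the Appendix applies to \eqref{red}, with the following consequence.

\begin{theorem}\label{cyl}
Let $\alpha<3/2$, and let $\varepsilon>0$ be small. Consider a configuration of size at most $\varepsilon$ which satisfies \eqref{c3} and
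\begin{equation}\label{compat}
\|E+DA_0\|_{H^1}+\big\|[A_0,E]+d_a^*F_a\big\|\leq\varepsilon .
\end{equation}
Then there is a solution on the cylinder for $|T|\leq c/\varepsilon$, with initial value $(a,E)$, such that
\begin{equation}\label{lip}
\|(a,b,e,p)\|_{W^{1,\infty}_T(H^1\times H^1\times L^2\times\g)}\lesssim\varepsilon .
\end{equation}
Two solutions of sufficiently small size with the same initial value $(a,E)$ are gauge equivalent.
\end{theorem}

\begin{proof}
By Lemma \ref{gauge}, some $g_0\in\mathcal G$ with $\|g_0-1\|_{H^2}\lesssim\varepsilon$ makes $a$ divergence free. The two fields in \eqref{compat} are conjugated by $g_0$, so the hypotheses persist with $C\varepsilon$ in place of $\varepsilon$. By Lemma \ref{gauge}(3), we can add to $A_0$ a function $\theta$ with $\|\theta\|_{H^2}\lesssim\varepsilon$ so that \eqref{c4} holds. The configuration is now the one associated with a point $u_0\in X$, $\|u_0\|_X\lesssim\varepsilon$, and $A_0-\tilde A_0$ is a constant of size $O(\varepsilon)$.

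We claim that $H'(u_0)=Jv_0$ with $\|v_0\|_X\lesssim\varepsilon$. The form $E+DA_0$ is still $O(\varepsilon)$ in $H^1$. The second field in \eqref{compat} has changed by $[\theta,E]$. Let $\bar\theta=\zeta\theta(N)+(1-\zeta)\theta(S)$, and write
\[
[\theta,E]=[\theta,e]-[\theta-\bar\theta,d\varphi_p]-[\bar\theta,d\varphi_p].
\]
The first two terms are $O(\varepsilon)$ in $L^2$, by \eqref{HR}. The third is the gradient of a function of $\chi$ in $W^{1,6/5}$, so it is orthogonal to divergence free forms. Finally, changing $A_0$ by a constant $c_0$ in \eqref{dH} adds $J([a,c_0],[\eta,c_0])$. The claim now follows from \eqref{dH}.

Proposition \ref{abs} gives a solution of \eqref{red} with $\|u\|_X+\|\dot u\|_X\lesssim\varepsilon$ for $|T|\leq c/\varepsilon$. Propositions \ref{ham} and \ref{equiv} turn it into a solution on the cylinder satisfying \eqref{lip}. We apply $g_0^{-1}$ to restore the data. This preserves \eqref{lip}, by Lemma \ref{gauge}(1).

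For uniqueness, use Lemma \ref{gauge} to make $a$ divergence free at all times. Let $\xi_0(T)$ be the component in $\ker\Lambda$ of the mean of $b$. Apply the gauge transformation $k(T)$, constant in space, defined by $\dot k=-\xi_0k$, $k(0)=1$. It commutes with $q$ and moves the mean of $b$ into $\ran\Lambda$. By Proposition \ref{equiv}, the two solutions become solutions of \eqref{red} with the same initial value. They coincide by Proposition \ref{abs}.
\end{proof}

We now return to Minkowski space through the Penrose map
\[
T\pm\chi=2\arctan(t\pm r),\qquad \Omega=\frac{2}{\la t+r\ra\la t-r\ra},\qquad s=\Omega r .
\]
It is a conformal diffeomorphism of $\R^{1+3}$ onto $\{|T|+\chi<\pi\}$, with conformal factor $\Omega^2$. It sends the line $r=0$ into the line over $N$, and its image does not meet the line over $S$.

\medskip\noindent\emph{The data.}
At $t=0$ we have $dT=\Omega\,dt$ and $d\chi=\Omega\,dr$. So the data on $S^3$ are the $1$-forms $a$ and $\Omega^{-1}E$, and $-\Omega\,d\varphi_p=(q+mp)\,x/r^3$. The field $x/\la x\ra^3-mx/r^3$ is $O(r)$ at the origin and $O(r^{-4})$ at infinity, with corresponding bounds on its gradient. Hence its product with $p$ can be absorbed in $e$ at the cost of a constant in \eqref{eps}.

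The operators $r\nabla_{\R^3}$ and $s\nabla_{S^3}$ have equivalent size, up to bounded terms of order zero, and the volume element of $S^3$ is $\Omega^3dx$. Thus \eqref{eps} gives, on $S^3$,
\[
|p|+\sum_{j\leq2}\|s^{j-2}\nabla^ja\|+\sum_{j\leq1}\|s^{j-1}\nabla^je\|\lesssim\varepsilon .
\]
Equation \eqref{c3} holds off the poles, and so it holds in $H^{-1}$. Take $A_0=\varphi_p$. Then
\[
E+DA_0=e+[a,\varphi_p],\qquad [A_0,E]=[\varphi_p,e]+\pi^{-1}[q,p]\,d\chi .
\]
Since $|\varphi_p|\lesssim s^{-1}$ and $|d\varphi_p|\lesssim s^{-2}$, condition \eqref{compat} holds with $C\varepsilon$. For small $\varepsilon$, Theorem \ref{cyl} provides a solution $\mathcal A=A_0\,dT+a$ on $|T|\leq\pi$. This range covers all of Minkowski space.

\medskip\noindent\emph{The solution.}
The weak Yang--Mills equations with a charge $q$ on a given timelike curve are conformally invariant in four dimensions. So the pullback of $\mathcal A$ satisfies \eqref{YM} in the sense of distributions. Using $t=\sin T/\Omega$ and $\Omega=\cos T+\cos\chi$, one finds
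\[
\frac{dt}r-\cot\chi\,dT=r\,dT+t\,d\chi=dL,\qquad L=\log\frac{\la t+r\ra}{\la t-r\ra}.
\]
The gauge transformation $g=e^{Lq}$ is Lipschitz, commutes with $q$, and equals $1$ for $t=0$ and for $r=0$. It therefore preserves the weak equations and the data. It transforms $\mathcal A$ into
\[
A=A^q+g^{-1}\big(a+(b-ph)\,dT\big)g .
\]
Estimate \eqref{stab} now follows from \eqref{lip}.

\medskip\noindent\emph{The decay.}
By symmetry we can assume $t\geq0$. Since $s^{-2}dT\wedge d\chi=r^{-2}dt\wedge dr$,
\[
g(F-F^q)g^{-1}=\mathcal F+p\,m\,\frac{dt\wedge dr}{r^2},\qquad \mathcal F=dT\wedge e+F_a .
\]
Let $W=\sup_{|T|<\pi}(|e|+|F_a|)$, with the norms of $S^3$. By \eqref{lip} and the Sobolev inequality in the variable $T$, we have $\|W\|_{L^2(S^3)}\lesssim\varepsilon$.

The forms $dT$ and $d\chi$ have Euclidean length $O(\la t-r\ra^{-2})$. The unit angular covectors of $S^3$ have Euclidean length $\Omega\leq2\la t-r\ra^{-2}$, and $dT\wedge d\chi=\Omega^2dt\wedge dr$. Hence $|\mathcal F|\lesssim\Omega\la t-r\ra^{-2}W$. For fixed $t$, the map $x\mapsto(\chi,\omega)$ is a diffeomorphism onto $S^3\setminus\{S\}$, with Jacobian $\Omega^2(\la t-r\ra^{-2}+\la t+r\ra^{-2})$. It follows that
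\[
\int_{\R^3}\la t-r\ra^2|\mathcal F|^2\,dx\lesssim\int_{S^3}W^2\lesssim\varepsilon^2 .
\]
For the other term we use $m\lesssim\chi\leq\min(\pi,2r)$. When $r<t$ we have $\chi<\pi/2$, and so also $\chi\lesssim s=\Omega r$. In all cases $(1+(t-r)_+)\,m\lesssim\min(1,r)$. Since $r^{-2}\min(1,r)\in L^2(\R^3)$ and $|p|\lesssim\varepsilon$, we obtain \eqref{decay}. This proves part (i).

\subsection{The main inequality}\label{ineq}
We still have to prove the estimate used for \eqref{coer}.

\begin{proposition}\label{hardy}
Let $w\in H^1$ and $e\in L^2$ be real $1$-forms on $S^3$ with $\dv w=0$ and $\dv e=w_\chi/s^2$. Then
\begin{equation}\label{key}
2\la\cot\chi\,w,e\ra-\|e\|^2\leq\tfrac49\|dw\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
In this proof integrals are over $(0,\pi)$ with respect to $d\chi$. For $U\in H^1_0(0,\pi)$,
\begin{equation}\label{1d}
\int U'^2\geq\frac14\int\frac{U^2}{s^2},\qquad \int2\cot\chi\;UU'=\int\frac{U^2}{s^2}.
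\end{equation}
The inequality follows from the substitution $U=\sqrt s\,V$, because $-(\sqrt s)''=\frac14(s^{-2}+1)\sqrt s$. The identity is an integration by parts.

Expand $w$ and $e$ in vector spherical harmonics. Both sides of \eqref{key}, and the constraints, split over the partial waves. In degree zero $w=v(\chi)\,d\chi$ with $s^2v$ constant. Since $w\in H^1$, this forces $w=0$, and \eqref{key} is clear.

Let $Y$ be a real normalized spherical harmonic of degree $l\geq1$, and set $\lambda=l(l+1)\geq2$. With $\star$ the Hodge operator of $S^2$, the corresponding components are
\[
w=vY\,d\chi+\tau\,dY+\psi\star dY,\qquad e=\frac f{s^2}\,Y\,d\chi+y\,dY+z\star dY .
\]
The constraint on $e$ reads
\begin{equation}\label{g1}
f'-\lambda y=v,
\end{equation}
and
\[
\|dw\|^2=\lambda\int(v-\tau')^2+\lambda\int\Big(\psi'^2+\frac{\lambda\psi^2}{s^2}\Big).
\]
The left hand side of \eqref{key} is $I_1+I_2$, where
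\[
I_1=\lambda\int(2\cot\chi\;\psi z-z^2),\qquad I_2=\int\Big(2\cot\chi\,(vf+\lambda\tau y)-\frac{f^2}{s^2}-\lambda y^2\Big).
\]
Since $w/s$, $dw$ and $e$ are square integrable, the functions $v$, $\tau/s$, $\psi/s$, $\tau'$, $\psi'$, $f/s$, $y$, $z$ are in $L^2(0,\pi)$. So is $f'$, by \eqref{g1}. In particular $\tau,\psi,f\in H^1_0(0,\pi)$.

For the first term, \eqref{1d} and $\lambda+\frac14\geq\frac94$ give
\[
I_1\leq\lambda\int\frac{\psi^2}{s^2}\leq\frac49\,\lambda\int\Big(\psi'^2+\frac{\lambda\psi^2}{s^2}\Big).
\]

For the second, set $U=f-\tau$. By \eqref{g1},
\[
vf+\lambda\tau y=ff'-\lambda yU,\qquad v-\tau'=U'-\lambda y .
\]
The identity in \eqref{1d}, applied to $f$, shows that $I_2=-\lambda\int(y^2+2\cot\chi\;yU)$. Put $\mu=9/4$. Minimizing a quadratic polynomial in $y$, we have pointwise
\begin{align*}
(U'-\lambda y)^2+\mu(y^2+2\cot\chi\;yU)&\geq U'^2-\frac{(\lambda U'-\mu\cot\chi\;U)^2}{\lambda^2+\mu}\\
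&=\frac{\mu}{\lambda^2+\mu}\big(U'^2+2\lambda\cot\chi\;UU'-\mu\cot^2\chi\;U^2\big).
\end{align*}
By \eqref{1d}, the integral of the last bracket is at least $(\frac14+\lambda-\mu)\int U^2/s^2\geq0$. Hence $I_2\leq\frac49\lambda\int(v-\tau')^2$. Adding the two bounds and summing over the partial waves gives \eqref{key}.
\end{proof}

\subsection{Critical and supercritical charges}
Let $\alpha\geq3/2$. Since $i\alpha$ is an eigenvalue of $\Lambda$, there is a real linear surjection $\nu:\g\to\mathbb C$ with $\nu\circ\Lambda=i\alpha\nu$. Fix $\rho\in C_c^\infty(1,2)$ with $\rho\geq0$ and $\rho\neq0$. Choose $\sigma\in C_c^\infty((1,2),\g)$ with $\nu(\sigma(r))=r^{i\alpha}\rho(r)$. Let $Z(\omega)$ be a rotation field on $S^2$, normalized in $L^2$, and set
\[
e(r\omega)=r^{-1}\sigma(r)Z(\omega).
\]
This field is divergence free, so the data $(0,E^q+\varepsilon_ne)$ satisfy Gauss' law.

Suppose that there are solutions $A_n$ with these data and $\|A_n-A^q\|_{H^1(Q)}=O(\varepsilon_n)$. A subsequence of $(A_n-A^q)/\varepsilon_n$ converges weakly in $H^1(Q)$ to some $w_0\,dt+w$. Since $H^1(Q)\subset L^4(Q)$, the nonlinear terms in the weak formulation are $O(\varepsilon_n^2)$. In the limit we obtain, for $r>0$,
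\[
\Big(\partial_t+\frac\Lambda r\Big)\mathcal E+[w_0,E^q]+\operatorname{curl}\operatorname{curl}w=0,\qquad \mathcal E=\Big(\partial_t+\frac\Lambda r\Big)w-\nabla w_0,
\]
with $w=0$ and $\mathcal E=e$ at $t=0$. Gradients and radial fields are orthogonal to $Z$ on each sphere. So the function
\[
\psi(t,r)=r\int_{S^2}\nu\big(w(t,r\omega)\cdot Z(\omega)\big)\,d\omega
\]
is a weak solution of
\[
\Big(\partial_t+\frac{i\alpha}r\Big)^2\psi-\partial_r^2\psi+\frac2{r^2}\psi=0,\qquad \psi|_{t=0}=0,\quad\partial_t\psi|_{t=0}=r^{i\alpha}\rho .
\]
By Hardy's inequality, $\psi/r$, $\partial_t\psi$ and $\partial_r\psi$ belong to $L^2((0,4)^2)$.

Let $\zeta_0$ be a smooth cutoff equal to $1$ on $[0,3]$ and to $0$ on $[7/2,\infty)$. For $k\geq1$ set
\[
\Psi(r)=\int_0^\infty e^{-kt}\zeta_0(t+r)\psi(t,r)\,dt .
\]
Then $\Psi/r\in L^2$, the function $\Psi$ vanishes for $r\geq7/2$, and
\begin{equation}\label{ode}
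-\Psi''+\Big(\Big(k+\frac{i\alpha}r\Big)^2+\frac2{r^2}\Big)\Psi=\Gamma,\qquad \Gamma=r^{i\alpha}\rho+\int_0^\infty e^{-kt}B\,dt .
\end{equation}
Here $B=2\zeta_0'(t+r)(\partial_t+i\alpha/r-\partial_r)\psi$ is square integrable and supported in $3\leq t+r\leq7/2$.

Let $z_1(r)=z(kr)$, with $z$ as in Section \ref{whit}. It solves the homogeneous version of \eqref{ode}. Let $z_2$ be a second solution, with Wronskian $1$. By variation of constants, $\Psi=c_1z_1+c_2z_2$, where $c_1'=z_2\Gamma$, $c_2'=-z_1\Gamma$, and $c_1=c_2=0$ for $r\geq7/2$. Since $z_j=O(r^{1/2}|\log r|)$ near $0$ and $\Gamma\in L^2$,
\[
\Psi=c_1(0)z_1+c_2(0)z_2+O(r^{3/2}\log^2r).
\]
For $\alpha\geq3/2$, no nonzero homogeneous solution divided by $r$ is square integrable near $0$. Hence $c_1(0)=c_2(0)=0$. In particular $\int z_1\Gamma\,dr=0$, that is,
\[
\int_1^2r^{i\alpha}\rho(r)z(kr)\,dr=-\iint e^{-kt}z(kr)B\,dt\,dr .
\]
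By \eqref{z}, the right hand side is $O(e^{-3k})$ as $k\to\infty$. The modulus of the left hand side is $(1+o(1))\int\rho\,e^{-kr}dr\gtrsim e^{-2k}$. This contradiction proves part (ii), and completes the proof of Theorem \ref{main}. \qed

\section{Appendix: convex Hamiltonians and Whittaker functions}

\subsection{An abstract evolution equation}
The proof below uses two classical devices from quasilinear hyperbolic problems: energy estimates with time derivatives only, as in \cite{DH}, and the relative energy of \cite{Da}.

\begin{proposition}\label{abs}
Let $X$ be a real Hilbert space and $J$ a bounded skew operator on $X$. Let $H$ and $R$ be smooth maps from a neighbourhood of $0$ to $\R$ and to $X$. Assume that $H'(0)=0$, $H''(0)\geq c_1I$ with $c_1>0$, $R(0)=0$ and $R'(0)=0$. If
\[
H'(u_0)=Jv_0,\qquad\|u_0\|_X+\|v_0\|_X\leq\varepsilon,
\]
and $\varepsilon$ is small, then \eqref{red} has a Lipschitz solution on $|T|\leq c/\varepsilon$ with $u(0)=u_0$ and $\|u\|_X+\|\dot u\|_X\lesssim\varepsilon$. Lipschitz solutions which stay in a fixed small ball are determined by their initial value.
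\end{proposition}

\begin{proof}
Norms and scalar products are those of $X$. We work in a ball where $H''\geq c_1/2$, where $H''$ and $H'''$ are bounded, and where $\|R'(u)\|\lesssim\|u\|$. Changing the signs of $J$, $R$ and $v_0$ reverses time, so we take $T\geq0$.

For $0<\delta\leq1$ the operator $J-\delta$ is invertible. Hence
\[
(J-\delta)v=H'(u)-\delta v_0,\qquad v=\dot u-R(u),\qquad u(0)=u_0,
\]
is an ordinary differential equation in $X$, and $v(0)=v_0$. Differentiating gives $(J-\delta)\dot v=H''(u)\dot u$, and so
\[
(H''(u)\dot u,\dot v)=-\delta\|\dot v\|^2\leq0 .
\]
Let $y=(H''(u)\dot u,\dot u)\simeq\|\dot u\|^2$. Since $\ddot u=\dot v+R'(u)\dot u$,
\[
\dot y\leq H'''(u)(\dot u,\dot u,\dot u)+2(H''(u)\dot u,R'(u)\dot u)\leq C(\sqrt y+\|u\|)\,y .
\]
The equation also gives $\|u\|\lesssim\|H'(u)\|\lesssim\sqrt y+\|u\|^2+\varepsilon$. If the ball is small enough, it follows that $\|u\|\lesssim\sqrt y+\varepsilon$. As $y(0)\lesssim\varepsilon^2$, a continuity argument shows that the solution exists for $T\leq c/\varepsilon$, with $\|u\|+\|\dot u\|\lesssim\varepsilon$ uniformly in $\delta$.

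Let $u_1,u_2$ be the solutions with parameters $\delta_1,\delta_2$. Put $w=u_1-u_2$ and $\mathcal M=\int_0^1H''(u_2+\tau w)\,d\tau$. The operator $\mathcal M$ is symmetric, uniformly positive and Lipschitz in $T$, and
\[
\mathcal Mw=J(v_1-v_2)+O(\delta_1+\delta_2),\qquad \dot w=v_1-v_2+O(\|w\|).
\]
Since $J$ is skew and the $v_j$ are bounded,
\[
\frac d{dT}(\mathcal Mw,w)=2(\mathcal Mw,\dot w)+(\dot{\mathcal M}w,w)\leq C\big(\delta_1+\delta_2+\|w\|^2\big).
\]
By Gronwall's lemma the solutions converge uniformly in $X$ as $\delta\to0$. Their derivatives converge weakly, so the limit solves \eqref{red} and satisfies the same bounds. The last computation, with $\delta_1=\delta_2=0$, proves uniqueness.
\end{proof}

\subsection{Whittaker functions}\label{whit}
The facts in this section can be found in \cite[\S13.14]{NIST}. The equation
\[
z''=\Big(1+\frac{2i\alpha}{x}+\frac{2-\alpha^2}{x^2}\Big)z,\qquad x>0,
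\]
is Whittaker's equation in the variable $2x$. Let $\alpha\geq3/2$ and $\gamma=\sqrt{\alpha^2-9/4}$. Near $0$ there is a basis of solutions with leading terms $x^{1/2\pm i\gamma}$ if $\gamma>0$, and with leading terms $x^{1/2}$ and $x^{1/2}\log x$ if $\gamma=0$. The remainders are $O(x^{3/2}|\log x|)$. Thus every solution is $O(x^{1/2}|\log x|)$ as $x\to0$, and only the zero solution has $z/x\in L^2(0,1)$. The particular solution $z(x)=2^{i\alpha}W_{-i\alpha,i\gamma}(2x)$ satisfies
\begin{equation}\label{z}
z(x)=x^{-i\alpha}e^{-x}(1+o(1))\quad\text{as }x\to\infty,\qquad |z(x)|\lesssim e^{-x}\quad\text{for all }x>0 .
\end{equation}

\end{document}
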